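\documentclass[a4paper,oneside,reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\title[Anomalous enhancement of diffusion]{Anomalous enhancement of diffusion by steady random flows in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Convection-diffusion equation, effective diffusivity, large P\'eclet number, Gaussian stream function, harmonic coordinates, level set percolation.}

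\begin{document}

\begin{abstract}
We estimate the effective diffusivity $D$ of a steady incompressible random flow in the plane as the molecular diffusivity $\kappa$ tends to zero. For smooth, non-degenerate stream functions built from independent localized eddies we prove that $\sqrt{\det D}\ge\kappa^{1/3+o(1)}$, and we show that the exponent $1/3$ is attained. Such disorder therefore always beats the $\kappa^{1/2}$ law of cellular flows. For a class of Gaussian stream functions that includes the Bargmann--Fock field we obtain $\kappa^{1/3+o(1)}\le D\le\kappa^{\alpha}$ with $\alpha>0$. This establishes, without percolation hypotheses, the existence of the anomalous regime predicted by Isichenko and Kalda, though not their value $3/13$ for the exponent.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is concerned with the convection-diffusion operator
\begin{equation}\label{eq:op}
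-\kappa\Delta u+b(x)\cdot\nabla u,\qquad b=(-\partial_2\psi,\partial_1\psi),\quad x\in\RR^2,
\end{equation}
whose stream function $\psi$ is a smooth stationary random field with short-range dependence. On large scales \eqref{eq:op} behaves like $-\dv(D\nabla u)$ with a constant symmetric matrix $D$, the effective diffusivity. We ask how $D$ depends on $\kappa$ as $\kappa\to0$.

There are two classical regimes. A periodic array of cells gives $D\asymp\kappa^{1/2}$, while an eddy diffusivity in the usual sense does not depend on $\kappa$. It has been expected since the late 1980s that a typical random flow, in particular a Gaussian one, follows neither of them, and that $D$ decays with an anomalous exponent strictly between $0$ and $1/2$. Our results are the following.

If $\psi$ is a sum of independent localized eddies and its distribution is non-degenerate, then for every $\varepsilon>0$ and all small $\kappa$
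\begin{equation}\label{eq:intro1}
\sqrt{\det D}\ge\kappa^{1/3+\varepsilon}.
\end{equation}
No symmetry, positivity of correlations or information about percolation is needed.

The exponent in \eqref{eq:intro1} is optimal in this class. We give a random cat's-eye flow for which $\sqrt{\det D}=\kappa^{1/3+o(1)}$.

If $\psi$ is the convolution of white noise with a nonzero Schwartz function $q\ge0$ having the symmetries of the square, then $D$ is scalar and
\begin{equation}\label{eq:intro2}
\kappa^{1/3+\varepsilon}\le D\le\kappa^{\alpha}
\end{equation}
for some $\alpha>0$. This covers the Bargmann--Fock field, whose covariance is $e^{-|x|^2/2}$. In terms of the P\'eclet number $\mathrm{Pe}=1/\kappa$, the enhancement $D/\kappa$ lies between $\mathrm{Pe}^{2/3-\varepsilon}$ and $\mathrm{Pe}^{1-\alpha}$. Both classical regimes are thus excluded by a power of $\kappa$. The predicted exponent for these Gaussian flows is $3/13$. We do not prove this value, nor that $\log D/\log\kappa$ converges.

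Homogenization of \eqref{eq:op} for square integrable $\psi$ was established in \cite{AM}, \cite{FP96}. The square-root law for cellular flows was found in \cite{Ch} and justified in \cite{FP94}, \cite{He}, \cite{Ko}. For random flows the law $D\sim\kappa^{3/13}$ was derived by a scaling argument from the exponents of planar percolation, see \cite{IK} and the review \cite{Is}. The same exponent appears in the theory of the quantum Hall effect \cite{SH}.

The closest mathematical work is that of Fannjiang and Papanicolaou \cite{FP97}. They obtain the law from variational principles, assuming properties of the level lines of $\psi$ that they describe as widely believed but unproved. They also treat a special class of random cellular flows, for which the percolation input is better established. Recent simulations for the Bargmann--Fock field \cite{Zh} agree with the prediction. The rigorous results of \cite{CMOW}, \cite{ABK} concern a different mechanism, namely superdiffusion caused by long-range correlations. We know of no earlier unconditional proof of either inequality in \eqref{eq:intro2}.

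Our proofs start from a known identity: $\det D-\kappa^2$ is the variance of $\psi$ with respect to the Jacobian of the harmonic coordinates. For periodic media it is formula (16) in \cite{Zh}. The positivity of this Jacobian is due to Alessandrini and Nesi \cite{AN01}, \cite{AN09}, and its role as a weight in the Hall effect was studied in \cite{BMM}. The identity alone gives no exponent. To obtain \eqref{eq:intro1} we show that the Jacobian cannot concentrate in a thin layer $\{|\psi-h|<\delta\}$. Because of the disorder, such a layer consists of channels that meet stagnation points only at intervals of about $1/\delta$. Diffusion crosses a channel over the length $\delta^2/\kappa$, and the two lengths agree when $\delta=\kappa^{1/3}$. The main analytic tool is Lemma~\ref{lem:range}, which bounds the range of a solution on a union of channels whatever their junctions look like. The only percolation input is a theorem of Muirhead and Vanneuville \cite{MV}, used for the upper bound in \eqref{eq:intro2}.

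Section~\ref{s:1} contains the assumptions and two propositions used throughout. In Section~\ref{s:2} we prove \eqref{eq:intro1}, see Theorem~\ref{th:lower}. Section~\ref{s:3} gives an upper bound in terms of the size of excursion clusters (Theorem~\ref{th:upper}) and the example showing that $1/3$ is optimal (Theorem~\ref{th:sharp}). Gaussian flows are the subject of Section~\ref{s:4}. The two propositions are proved in Section~\ref{s:5}.

\section{Problem statement}\label{s:1}

Let $Q=[0,1]^2$. Stationarity always refers to shifts by $\ZZ^2$, and for a stationary field $X$ we write $\av X=\EE\int_QX\,dx$. Let $J$ be the rotation by $\pi/2$. The operator \eqref{eq:op} then equals $-\dv((\kappa+\psi J)\nabla u)$. We use the following assumptions.
\begin{itemize}
\item[\bf(H1)] $\psi(x)=\sum_{z\in\ZZ^2}\psi_z(x-z)$, where the $\psi_z$ are independent, identically distributed random $C^\infty$ functions, and $\sup_x(1+|x|)^k|\nabla^j\psi_0(x)|$ has finite moments of all orders for all $j,k\ge0$.
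\item[\bf(H2)] There is $C_0$ such that for all $t\in\RR$ and $\delta>0$
\[
\av{\one\{|\psi-t|\le\delta\}}\le C_0\delta,\qquad
\av{\one\{|\psi-t|\le\delta,\ |\nabla\psi|^2\le\delta\}}\le C_0\delta^2 .
\]
\end{itemize}
Condition (H2) holds if $\psi(x)$ and $(\psi(x),\nabla\psi(x))$ have densities bounded uniformly in $x$. It fails for a periodic cellular flow, whose saddles all lie on one level.

We recall the cell problem, see \cite{JKO}. Let $\phi$ be a bounded stationary field depending on $(\psi_z)$. For each $e\in\RR^2$ there is a solution $f_e$, unique up to a constant, of
\begin{equation}\label{eq:cell}
\dv\big((\kappa+\phi J)\nabla f\big)=0\quad\text{in }\RR^2
\end{equation}
whose gradient is stationary and square integrable, with $\av{\nabla f_e}=e$. A symmetric matrix $D=D(\phi)$ and a number $h=h(\phi)$ are defined by
\[
\av{(\kappa+\phi J)\nabla f_e}=(D+hJ)e,
\]
and one has
\begin{equation}\label{eq:energy}
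e\cdot De=\kappa\av{|\nabla f_e|^2}\ge\kappa|e|^2 .
\end{equation}

\begin{definition}
The effective diffusivity of \eqref{eq:op} is $D(\psi)=\lim_{T\to\infty}D(\psi^T)$, where $\psi^T=\max(-T,\min(\psi,T))$. We write $D_*=\sqrt{\det D}$.
\end{definition}

The limit exists, as we check in Section~\ref{s:5}, and it is the effective diffusivity of \cite{AM}, \cite{FP96}.

It is convenient to replace $\psi$ by a bounded field that has finite range of dependence and level sets of controlled complexity. Fix $\eta\in(0,1/10)$ and put
\[
R=\lceil\kappa^{-\eta}\rceil,\qquad M=R^4,\qquad\Lambda=\lceil1/\kappa\rceil,\qquad\QQ=[-\Lambda,\Lambda]^2 .
\]
In Sections \ref{s:1}--\ref{s:3} an exponent $C$ in $R^C$ is an absolute constant, which may change from line to line. Constants that depend on $\eta$, on other fixed parameters or on the law of $\psi$ are less than $R$ for small $\kappa$, and are absorbed in $R^C$.

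\begin{proposition}\label{prop:approx}
Assume {\rm(H1)}. For all small $\kappa$ there is a stationary $C^2$ field $\phi$ with the following properties.
\begin{itemize}
\item[(a)] $|\phi|,|\nabla\phi|,|\nabla^2\phi|\le M$, and $\phi(x)$ depends only on those $\psi_z$ with $|z-x|\le2R$.
\item[(b)] For every $t$ and every closed axis-parallel square $S$ of side at most $3R$, the set $S\cap\{\phi=t\}$ has at most $R^C$ connected components. If $\nabla\phi\ne0$ on this set, its length is at most $R^C$.
\item[(c)] $\PP(\|\psi-\phi\|_{C^1(Q)}>\kappa)\le\kappa^{100}$, and $\frac12D(\phi)\le D(\psi)\le2D(\phi)$.
\end{itemize}
\end{proposition}

From now on $f_e$, $D$, $D_*$ and $h$, written without an argument, refer to this field $\phi$. Every solution $f$ of \eqref{eq:cell} is of class $C^2$ and has a conjugate function $g$, defined up to a constant by $J\nabla g=(\kappa+\phi J)\nabla f$. Equivalently, for any $t\in\RR$,
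\begin{equation}\label{eq:conj}
\nabla(g-tf)=(\phi-t-\kappa J)\nabla f .
\end{equation}
We denote by $g_e$ the conjugate of $f_e$. Let $e_1,e_2$ be the columns of $D_*^{1/2}D^{-1/2}$, and write $f_j=f_{e_j}$, $g_j=g_{e_j}$. Put
\[
W=\det(\nabla f_1,\nabla f_2),\qquad\mu(V)=\kappa\int_V\big(|\nabla f_1|^2+|\nabla f_2|^2\big)dx .
\]
Since $\det(e_1,e_2)=1$, the standard basis would give the same $W$. By \eqref{eq:energy},
\begin{equation}\label{eq:mu}
\EE\,\mu(2\QQ)=8D_*|\QQ| .
\end{equation}
We call an event \emph{exceptional} if it depends only on those $\psi_z$ with $|z|\le10\Lambda$ and has probability at most $\kappa^{20}$.

\begin{proposition}\label{prop:W}
For all small $\kappa$ the following statements hold.
\begin{itemize}
\item[(a)] Almost surely, $(g_e,f_e)$ is a homeomorphism of $\RR^2$ for every $e\neq0$, the map $(f_1,f_2)$ is injective, and $W\ge0$.
\item[(b)] $\av W=1$, and for every $t\in\RR$
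\begin{equation}\label{eq:id}
\av{((\phi-t)^2+\kappa^2)W}=(h-t)^2+D_*^2 .
\end{equation}
\item[(c)] If $\mathcal E$ is exceptional, then $\EE\big[\one_{\mathcal E}\int_\QQ W\,dx\big]\le\kappa^{10}|\QQ|$.
\end{itemize}
\end{proposition}

\section{The case of non-degenerate disorder}\label{s:2}

\begin{theorem}\label{th:lower}
Let {\rm(H1)} and {\rm(H2)} hold. Then for every $\varepsilon>0$ and all sufficiently small $\kappa$
\[
D_*(\psi)\ge\kappa^{1/3+\varepsilon}.
\]
\end{theorem}

Fix $\varepsilon\in(0,1/100)$ and set
\[
\delta=\kappa^{1/3+\varepsilon},\qquad n=\lceil\kappa^{-1/3}\rceil,\qquad
\LL=\{|\phi-h|<4\delta\},\qquad\LL_0=\{|\phi-h|\le\delta\}.
\]
We take $\eta$ so small that each of the finitely many factors $R^C$ in this section is at most $\kappa^{-\varepsilon/2}$. Note that $h$ is deterministic. By \eqref{eq:id} with $t=h$,
\begin{equation}\label{eq:cheb}
1\le\av{W\one_{\LL_0}}+D_*^2/\delta^2 .
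\end{equation}
It remains to bound $\av{W\one_{\LL_0}}$, which is the mean area of the image of $\LL_0$ under $(f_1,f_2)$.

\subsection{The range of a solution on a part of the layer}
The first lemma is deterministic.

\begin{lemma}\label{lem:range}
Let $f$ solve \eqref{eq:cell}, and suppose that $(g,f)$ is a homeomorphism of $\RR^2$. Let $V\subset\LL$ be a bounded Borel set and let $A\subset V\cap\LL_0$ be compact. Assume that
\begin{itemize}
\item[(i)] for every $t$ the set $V\cap\{\phi=t\}$ has at most $N$ connected components, $N\ge1$;
\item[(ii)] every $C^1$ arc in $\LL$ that joins $A$ to $\LL\setminus V$ has length at least $\ell$ inside $V$.
\end{itemize}
Then the Lebesgue measure of $f(A)\subset\RR$ satisfies
\[
|f(A)|^2\le C\Big(\frac{|V|}{\kappa\ell^2}+\frac{N^4}{\delta}+\frac{N^4M^2\kappa|V|}{\delta^4}\Big)\,\kappa\int_V|\nabla f|^2dx
\]
with an absolute constant $C$.
\end{lemma}

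\begin{proof}
Replacing $\phi,g$ by $\phi-h,\ g-hf$, we may assume $h=0$. Let $I$ be any number greater than $\kappa\int_V|\nabla f|^2$. Put
\[
\sigma(t)=\kappa\int_{V\cap\{\phi=t\}}|\nabla f|\,ds,\qquad
H(\lambda)=\kappa\int_{V\cap\{f=\lambda\}}|\nabla f|\,ds .
\]
The coarea formula and the Cauchy--Schwarz inequality give
\[
\int\sigma(t)\,dt\le M\sqrt{\kappa|V|I},\qquad\int H(\lambda)\,d\lambda\le I .
\]
By Sard's theorem we can choose regular values $t_1^\pm\in\pm(\delta,\frac32\delta)$ and $t_2^\pm\in\pm(\frac52\delta,3\delta)$ of $\phi$ at which
\[
\sigma\le\sigma_0:=3M\delta^{-1}\sqrt{\kappa|V|I}.
\]
Let $t$ be one of these four values. Each component $\mathcal C$ of $V\cap\{\phi=t\}$ is a connected subset of a one-dimensional manifold, and $|\nabla(g-tf)|=\kappa|\nabla f|$ on it by \eqref{eq:conj}. Hence there is a constant $c(\mathcal C)$ such that
\begin{equation}\label{eq:const}
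|g-tf-c(\mathcal C)|\le\sigma_0\quad\text{on }\mathcal C .
\end{equation}

Almost every $\lambda\in f(A)$ is a regular value of $f$. For such $\lambda$ the set $\{f=\lambda\}$ is a $C^2$ curve that tends to infinity in both directions. Follow it from a point of $A$ until $|\phi|$ first equals $3\delta$, or forever if this never happens. There are two cases.

\emph{The arc so obtained leaves $V$.} By (ii), the length of $V\cap\{f=\lambda\}$ is at least $\ell$. By the coarea formula, the measure of such $\lambda$ is at most
\[
\ell^{-1}\int_V|\nabla f|\,dx\le\ell^{-1}\sqrt{|V|I/\kappa}.
\]

\emph{The arc stays in $V$.} Since $V$ is bounded, the arc reaches $\{|\phi|=3\delta\}$. For one choice of sign it contains points $y_j$ with $\phi(y_j)=t_j:=t_j^\pm$, $j=1,2$. Let $\mathcal C_j$ be the component containing $y_j$. By \eqref{eq:conj}, the derivative of $g$ along the arc has modulus $\kappa|\nabla f|$, so $|g(y_2)-g(y_1)|\le H(\lambda)$. Together with \eqref{eq:const} this gives
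\[
\big|(t_2-t_1)\lambda+c(\mathcal C_2)-c(\mathcal C_1)\big|\le H(\lambda)+2\sigma_0 .
\]
Outside a set of measure at most $\sqrt{I/\delta}$ we have $H(\lambda)\le\sqrt{\delta I}$. There are at most $2N^2$ possible pairs $(\mathcal C_1,\mathcal C_2)$, and $|t_2-t_1|\ge\delta$. The remaining $\lambda$ therefore lie in $2N^2$ intervals of length at most $2(\sqrt{\delta I}+2\sigma_0)/\delta$.

Adding the three contributions and letting $I$ decrease to $\kappa\int_V|\nabla f|^2$ completes the proof.
\end{proof}

\subsection{The geometry of the layer}
The closed squares $R(j+Q)$, $j\in\ZZ^2$, will be called \emph{blocks}. A block is \emph{bad} if it contains a point at which
\[
|\phi-h|\le4\delta,\qquad|\nabla\phi|^2\le32M\delta,
\]
and \emph{good} otherwise.

Let $x\in\LL$ lie in a good block, and consider the trajectory of $\dot y=\nabla\phi/|\nabla\phi|^2$ through $x$. Along it $\phi$ increases with unit speed, and $|\nabla\phi|^2$ changes with speed at most $2M$. The trajectory therefore exists while $\phi$ runs over $[h-4\delta,h+4\delta]$, and $|\nabla\phi|^2\ge16M\delta$ there. This piece has length at most $2\sqrt{\delta/M}\le1$. We call its part in $\LL$ the \emph{fibre} through $x$. Two fibres are equal or disjoint, and each meets $\Gamma=\{\phi=h\}$ exactly once.

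We define a graph with two kinds of vertices. Each vertex $v$ belongs to a block and has a \emph{region} $U(v)\subset\LL$.
\begin{itemize}
\item Every bad block $S$ is a vertex. Its region consists of the points of $\LL$ within sup-distance $1$ of $S$.
\item For every good block $S$, each connected component of $\Gamma\cap S$ is a vertex, called a \emph{link}. Its region is the union of the fibres through its points.
\end{itemize}
Two vertices are adjacent if their regions intersect. We write $B(v,r)$ for the closed balls in the graph distance, and $U(B)$ for the union of the regions of the vertices in $B$.

Each region is closed in $\LL$ and lies within sup-distance $1$ of its block. The regions cover $\LL$. Indeed, if $x\in\LL$ lies in a good block, its fibre meets $\Gamma$ within distance $1$, at a point that belongs to a link or to a bad block. Adjacent vertices belong to equal or touching blocks, and two links are adjacent only if they intersect. By Proposition~\ref{prop:approx}(b), each block has at most $R^C$ vertices and each link has length at most $R^C$.

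The next lemma says that up to the scale $n$ the graph is essentially one-dimensional.

\begin{lemma}\label{lem:growth}
Outside an exceptional event, the following holds for every vertex $v$ whose block meets $2\QQ$. The ball $B(v,4n)$ contains at most $R$ bad blocks and at most $R^Cn$ vertices, and $|U(B(v,4n))|\le R^3$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Fix a block $S_0$. Let $\mathcal V$ be a set of vertices, each joined to a vertex of $S_0$ by a path in $\mathcal V$ of length at most $4n$. We claim that, for an absolute integer $C_1$,
\begin{equation}\label{eq:m}
\text{if $\mathcal V$ contains at most $R$ bad blocks, then }\ \#\mathcal V<m:=R^{C_1}n .
\end{equation}
Call a link a source if it belongs to $S_0$ or is adjacent to a bad block in $\mathcal V$. There are at most $R^C$ sources. Each link in $\mathcal V$ is joined to a source by a chain of at most $4n+1$ links, in which consecutive links intersect. The union of the chain is a connected subset, of length at most $R^Cn$, of the one-dimensional manifold $\Gamma\cap\{\nabla\phi\ne0\}$. All chains from a given source therefore lie in a single arc or closed curve of length at most $R^Cn$. This curve meets at most $R^Cn$ blocks, and \eqref{eq:m} follows.

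\smallskip
\textbf{Step 2.} For a block $S$ put
\[
Y_S=\max\big(\one\{S\text{ is bad}\},\ R^{-2}|S\cap\LL|\big)\in[0,1].
\]
We show that $p:=\EE Y_S\le R^C\delta$. By Proposition~\ref{prop:approx}(c), apart from an event of probability $R^C\kappa^{100}$ we have $\|\psi-\phi\|_{C^1}\le\kappa$ in the $1$-neighbourhood of $S$. In that case $S\cap\LL\subset\{|\psi-h|\le5\delta\}$, and the first inequality in (H2) bounds the area term.

If, in addition, $S$ is bad, consider the disc of radius $\sqrt\delta$ around a point that makes it bad. On this disc $|\nabla\phi|\le7M\sqrt\delta$, and hence
\[
|\psi-h|\le64M^2\delta,\qquad|\nabla\psi|^2\le64M^2\delta .
\]
By (H2), the part of the $1$-neighbourhood of $S$ where these two inequalities hold has expected area at most $R^C\delta^2$. The disc has area $\pi\delta$, so Markov's inequality gives $\PP(S\text{ is bad})\le R^C\delta$.

\smallskip
\textbf{Step 3.} Run a breadth-first search from the vertices of $S_0$ up to depth $4n$, adding one vertex at a time, and stop it early if $m$ vertices have been found. Let $\mathcal V$ be the set found. Let $\mathcal S$ be the set of blocks that equal or touch the block of some vertex in $\mathcal V$. We estimate $\sum_{S\in\mathcal S}Y_S$.

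The variable $Y_S$ depends only on the group $G_S$ of those $\psi_z$ with $\operatorname{dist}(z,S)\le2R$. Colour the block $R(j+Q)$ by the class of $j$ modulo $7\ZZ^2$. Groups of the same colour are disjoint.

Fix a colour, and reveal first all $\psi_z$ that lie in no group of this colour. Next reveal, one by one, the groups of this colour that come within distance $10R$ of $S_0$. Whenever the search finds a vertex, do the same for its block, skipping groups already revealed. This information determines the neighbours of that vertex, so the search can continue. At most $Cm$ groups are revealed, and they include $G_S$ for every $S\in\mathcal S$ of the chosen colour.

The choice of the next group depends only on what has been revealed. Conditionally on the past, that group therefore has its original law, and the conditional mean of $\kappa^{-\varepsilon Y_S/2}$ is at most $1+p\kappa^{-\varepsilon/2}$. Let $Z$ be the sum of $Y_S$ over the revealed groups. Since $Cmp\le R^C\kappa^{\varepsilon}\le\kappa^{\varepsilon/2}$, we get
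\[
\EE\,\kappa^{-\varepsilon Z/2}\le\big(1+p\kappa^{-\varepsilon/2}\big)^{Cm}\le3,
\qquad\PP(Z>60/\varepsilon)\le3\kappa^{30}.
\]

Take a union bound over the $49$ colours and over the $O(\Lambda^2)$ blocks $S_0$ that meet $2\QQ$. With probability at least $1-\kappa^{20}$ we have $\sum_{S\in\mathcal S}Y_S\le49\cdot60/\varepsilon\le R$ for all these $S_0$. Then $\mathcal V$ contains at most $R$ bad blocks, and $|U(\mathcal V)|\le R^3$. By \eqref{eq:m} the search was not stopped early, so $\mathcal V$ contains $B(v,4n)$ for every vertex $v$ of $S_0$.

Finally, $nR=o(\Lambda)$, so the conclusion of the lemma depends only on the restriction of $\phi$ to $3\QQ$. Its failure is thus an exceptional event.
\end{proof}

\subsection{Proof of Theorem \ref{th:lower}}
Suppose that the conclusion of Lemma~\ref{lem:growth} holds. Among the vertices whose regions meet $\QQ$, choose a maximal family $\{v_i\}$ with mutual graph distances greater than $n$. Put
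\[
A_i=U(B(v_i,n))\cap\LL_0,\qquad V_i=U(B(v_i,2n)).
\]
The compact sets $A_i$ cover $\QQ\cap\LL_0$. Also $V_i\subset\frac32\QQ$ and $|V_i|\le R^3$.

Each point $x$ belongs to at most $R^C$ of the sets $V_i$. To see this, suppose that it belongs to at least two, and take a vertex $w$ with $x\in U(w)$. The corresponding $v_i$ are within distance $2n+1$ of $w$, so they lie in one component of the graph. The balls $B(v_i,\lfloor n/2\rfloor)$ are then disjoint, contain at least $n/2$ vertices each, and lie in $B(w,4n)$. The last ball has at most $R^Cn$ vertices.

We now check the hypotheses of Lemma~\ref{lem:range} for $A_i\subset V_i$.

(i) Each link in $B(v_i,2n)$ is joined, by a chain of links in this ball, to $v_i$ or to a link adjacent to a bad block in the ball. The union of the links in the ball therefore has at most $R^C$ components. The same holds for its image on any level $t\in(h-4\delta,h+4\delta)$ under the flow along fibres. Each of the at most $R$ bad blocks adds at most $R^C$ components, by Proposition~\ref{prop:approx}(b). So (i) holds with $N=R^C$.

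(ii) Given an arc in $\LL$ from $A_i$ to $\LL\setminus V_i$, let $\Sigma$ be its maximal initial part contained in $V_i$. The regions form a locally finite closed cover of $\LL$. Hence the endpoint of $\Sigma$ also lies in the region of a vertex outside $B(v_i,2n)$, and the vertices whose regions meet $\Sigma$ form a connected subgraph. This subgraph meets $B(v_i,n)$, so it has more than $n$ vertices. Thus $\Sigma$ passes within distance $2$ of at least $nR^{-C}$ blocks, and (ii) holds with $\ell=nR^{-C}$.

Since
\[
\frac1{\kappa n^2}+\frac1\delta+\frac\kappa{\delta^4}\le3\kappa^{-1/3-4\varepsilon},
\]
Lemma~\ref{lem:range} gives $|f_j(A_i)|^2\le R^C\kappa^{-1/3-4\varepsilon}\mu(V_i)$ for $j=1,2$. The map $(f_1,f_2)$ is injective and sends $A_i$ into $f_1(A_i)\times f_2(A_i)$. Consequently,
\[
\int_{\QQ\cap\LL_0}W\,dx\le\sum_i|f_1(A_i)|\,|f_2(A_i)|\le R^C\kappa^{-1/3-4\varepsilon}\mu(2\QQ).
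\]
We take expectations, using \eqref{eq:mu} and, on the exceptional event, Proposition~\ref{prop:W}(c). Substituting the result in \eqref{eq:cheb}, we obtain
\[
1\le\kappa^{-1/3-5\varepsilon}D_*+\kappa^{10}+\kappa^{-2/3-2\varepsilon}D_*^2 .
\]
Hence $D_*\ge\frac12\kappa^{1/3+5\varepsilon}$ for small $\kappa$. By Proposition~\ref{prop:approx}(c), $D_*(\psi)\ge\kappa^{1/3+6\varepsilon}$. As $\varepsilon$ can be taken arbitrarily small, the theorem follows. \qed

\section{The case of small excursion clusters}\label{s:3}

For the upper bound we replace (H2) by the following condition, which depends on a parameter $\gamma>0$.
\begin{itemize}
\item[\bf(H3)] For every $K$, the probability that some connected component of $\{|\psi|>\delta\}$ meets $Q$ and meets more than $\delta^{-\gamma}$ of the squares $z+Q$, $z\in\ZZ^2$, is $O(\delta^K)$ as $\delta\to0$.
\end{itemize}

\begin{theorem}\label{th:upper}
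Let {\rm(H1)} and {\rm(H3)} hold. Then for every $\varepsilon>0$ and all sufficiently small $\kappa$
\[
D_*(\psi)\le\kappa^{1/(2+\gamma)-\varepsilon}.
\]
\end{theorem}

\begin{proof}
Put $\delta=\kappa^{1/(2+\gamma)}$ and $L=\delta^{-\gamma}$. Then $\kappa L=\delta^2$ and $L=o(\Lambda)$. Let $\mathcal E$ be the event that some component of $\{|\phi|>2\delta\}$ meets $\QQ$ and more than $L$ unit squares. If this happens, a connected subset of that component contained in $3\QQ$ has the same property. So $\mathcal E$ is determined by $\phi$ in $3\QQ$. When $|\psi-\phi|\le\kappa$ in $3\QQ$, this subset lies in $\{|\psi|>\delta\}$. By (H3) and Proposition~\ref{prop:approx}(c), the event $\mathcal E$ is exceptional.

Suppose that $\mathcal E$ does not occur. Let $t\in(2\delta,3\delta)$ be a regular value of $\phi$, and let $O$ be a component of $\{\phi>t\}$ that meets $\QQ$. Its outer boundary $\mathcal C$ is a $C^2$ Jordan curve in $2\QQ\cap\{\phi=t\}$. By Proposition~\ref{prop:approx}(b), its length is at most $R^CL$. Put $w_j=g_j-tf_j$. By \eqref{eq:conj},
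\[
\det(\nabla w_1,\nabla w_2)=((\phi-t)^2+\kappa^2)W\ge0\ \text{ in }\RR^2,\qquad
|\nabla w_j|=\kappa|\nabla f_j|\ \text{ on }\mathcal C .
\]
Fix $x_0\in\mathcal C$ and apply Stokes' formula in the domain enclosed by $\mathcal C$. We get
\begin{align*}
\int_O(\phi-t)^2W\,dx&\le\oint_{\mathcal C}(w_1-w_1(x_0))\,dw_2
\le\kappa^2\int_{\mathcal C}|\nabla f_1|\,ds\int_{\mathcal C}|\nabla f_2|\,ds\\
&\le R^C\delta^2\int_{\mathcal C}\kappa\big(|\nabla f_1|^2+|\nabla f_2|^2\big)ds .
\end{align*}
Distinct components have disjoint boundaries, because $t$ is regular. We sum over the components and average over $t\in(2\delta,3\delta)$, using the coarea formula and $|\nabla\phi|\le M$. The components of $\{\phi<-t\}$ are treated in the same way. This gives
\[
\int_\QQ(|\phi|-3\delta)_+^2W\,dx\le R^C\delta\,\mu(2\QQ).
\]
By \eqref{eq:mu} and Proposition~\ref{prop:W}(c), it follows that $\av{(|\phi|-3\delta)_+^2W}\le R^C\delta D_*+M^2\kappa^{10}$. Now \eqref{eq:id} with $t=0$ yields
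\[
D_*^2\le\kappa^2+18\delta^2+2\av{(|\phi|-3\delta)_+^2W}\le20\delta^2+R^C\delta D_* .
\]
Thus $D_*(\psi)\le2D_*\le R^C\delta$, and it suffices to take $\eta$ small.
\end{proof}

\noindent\textbf{Example (a random cat's-eye flow).}
Let $\theta$ be a smooth function supported in $\{|x|<1/10\}$, with $0\le\theta\le1$ and $\theta=1$ for $|x|\le1/20$. Let $\zeta_y$, $y\in\frac12\ZZ^2$, be independent random variables, uniform on $[-1,0]$ if $y\in(0,\frac12)+\ZZ^2$ and uniform on $[0,1]$ otherwise. Put
\begin{equation}\label{eq:cat}
\psi(x)=\cos2\pi x_1+\cos2\pi x_2+a\sum_{y\in\frac12\ZZ^2}\zeta_y\,\theta(x-y).
\end{equation}

\begin{theorem}\label{th:sharp}
For every sufficiently small fixed $a>0$ the field \eqref{eq:cat} satisfies {\rm(H1)} and {\rm(H2)}, and
\[
\lim_{\kappa\to0}\frac{\log D_*(\psi)}{\log\kappa}=\frac13 .
\]
In particular, the exponent in Theorem~\ref{th:lower} cannot be improved.
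\end{theorem}

\begin{proof}
Condition (H1) follows by splitting the periodic part with a smooth partition of unity.

We check (H2). On the disc $|x-y|\le1/20$ the variable $\psi(x)$ has density at most $1/a$. The gradient is deterministic there, and $|\nabla\psi(x)|\ge c|x-y|$. Both bounds in (H2) therefore hold on these discs. Outside the discs $|\nabla\psi|\ge c>0$ if $a$ is small, and $\nabla^2\psi$ is bounded. In that part of $Q$ the first set in (H2) has area $O(\delta)$, and the second is empty for $\delta<c^2$.

We turn to (H3). For small $a$ we have $\psi\le0$ on the lines $x_2\in\frac12+\ZZ$ and $\psi\ge0$ on the lines $x_2\in\ZZ$. On the vertical segment of length $1$ centred at $y$,
\[
\psi\le a\zeta_y\quad\text{if }y\in(\tfrac12,0)+\ZZ^2,\qquad
\psi\ge a\zeta_y\quad\text{if }y\in(0,\tfrac12)+\ZZ^2 .
\]
A component of $\{\psi>\delta\}$ is thus confined to a strip between two consecutive lines of the first family. It cannot cross a segment of the first kind with $a|\zeta_y|\le\delta$. For $\delta<a$ these barriers occur independently with probability $\delta/a$. The components of $\{\psi<-\delta\}$ are confined in the same way by the lines and segments of the second kind.

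The probability in (H3) is therefore $O(\exp(-c\delta^{1-\gamma}))$, and (H3) holds for every $\gamma>1$. Theorems \ref{th:lower} and \ref{th:upper} now give the result.
\end{proof}

\begin{remark}
The verification of (H1) and (H2) applies to any independent, uniformly bounded $\zeta_y$ whose laws are $\ZZ^2$-periodic in $y$ and have bounded densities. By Theorem~\ref{th:lower}, an arbitrarily small perturbation of this kind destroys the square-root law of the cellular flow.
\end{remark}

\section{The Gaussian case}\label{s:4}

\begin{theorem}\label{th:gauss}
Let $\psi=q*\xi$, where $\xi$ is planar white noise and $q\not\equiv0$ is a real Schwartz function.
\begin{itemize}
\item[(i)] For every $\varepsilon>0$ and all small $\kappa$ one has $D_*(\psi)\ge\kappa^{1/3+\varepsilon}$.
\item[(ii)] Suppose, in addition, that $q\ge0$ and that $q$ is invariant under rotation by $\pi/2$ and under reflection in a coordinate axis. Then $D(\psi)$ is scalar, and there is $\alpha>0$ such that for every $\varepsilon>0$ and all small $\kappa$
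\[
\kappa^{1/3+\varepsilon}\le D(\psi)\le\kappa^\alpha .
\]
\end{itemize}
\end{theorem}

The Bargmann--Fock field corresponds to $q(x)=\sqrt{2/\pi}\,e^{-|x|^2}$.

\begin{proof}
(i) Put $\psi_z(x)=\int_{z+Q}q(x+z-y)\,\xi(dy)$. Every derivative of $\psi_0$ at $x$ is Gaussian, with variance decaying faster than any power of $|x|$. The Sobolev embedding on unit squares gives (H1). The functions $q,\partial_1q,\partial_2q$ are linearly independent, as their Fourier transforms show. Hence $(\psi(x),\nabla\psi(x))$ is a non-degenerate Gaussian vector, and (H2) holds. Theorem~\ref{th:lower} applies.

(ii) The law of $\psi$ is invariant under rotation by $\pi/2$, so $D(\psi)$ is scalar. By Theorem~\ref{th:upper}, it is enough to verify (H3) for some $\gamma$.

We use \cite[Theorem 1.15]{MV}. Under the present assumptions it provides $\beta>0$ with the following property: for every rectangle $P$ and each pair of its opposite sides, the probability that $\{\psi\ge-s^{-\beta}\}$ crosses $sP$ between these sides tends to $1$ as $s\to\infty$.

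Define $s$ by $s^{-\beta}=\delta/4$. Let $\psi'=(q\,\chi(\cdot/s))*\xi$, where $\chi$ is a smooth cut-off supported in the unit disc and equal to $1$ near the origin. Since $q$ is a Schwartz function,
\begin{equation}\label{eq:cut}
\PP\Big(\sup_{|x|\le s^2}|\psi-\psi'|>\delta/4\Big)=O(\delta^K)\quad\text{for every }K .
\end{equation}
The frame of width $s$ around the square $s(j+Q)$ is a union of four rectangles with sides $3s$ and $s$. Call $j\in\ZZ^2$ open if $\{\psi'\ge-\delta/2\}$ crosses each of them lengthwise. By the quoted theorem and \eqref{eq:cut}, a site is open with probability tending to $1$ as $\delta\to0$. The states of the sites have a range of dependence that is bounded independently of $s$.

A path in $\{\psi'<-\delta/2\}$ of diameter greater than $5s$ cannot meet the square of an open site, since the four crossings surround that square. Such a path from $Q$ to the circle $|x|=s^2$ therefore produces a self-avoiding chain of at least $cs$ touching squares, starting near the origin, none of whose sites is open. The number of chains of a given length is at most exponential in the length, and a fixed fraction of the sites of each chain are independent. For small $\delta$ this event thus has probability $O(e^{-cs})$.

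By \eqref{eq:cut}, a component of $\{\psi<-\delta\}$ joins $Q$ to $|x|=s^2$ with probability $O(\delta^K)$. The same holds for $\{\psi>\delta\}$, because $-\psi$ and $\psi$ have the same law. Hence (H3) holds for every $\gamma>4/\beta$.
\end{proof}

\section{Auxiliary results on the cell problem}\label{s:5}

It remains to prove Propositions \ref{prop:approx} and \ref{prop:W}. Only (H1) is used here. The tools are adaptations of known ones: piecewise Taylor approximation to control level sets \cite{YC}, the quasiregular mapping argument of \cite{AN01}, \cite{AN09}, and resampling of the coefficients, familiar from quantitative homogenization \cite{GO}.

\subsection{Construction of $\phi$}
Put $k=\lceil100/\eta\rceil+9$. Below, $C_k$ denotes constants depending on $k$ and on the law of $\psi$. Let $\omega$ be the tensor product of two centred cubic B-splines. It is of class $C^2$, supported in $[-2,2]^2$ and polynomial on unit squares, and its integer translates sum to $1$.

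For $y\in R^{-1}\ZZ^2$ let $P_y$ be the Taylor polynomial of degree $k$ at $y$ of $\sum_{|z-y|\le R}\psi_z(\cdot-z)$. If one of its coefficients in powers of $x-y$ exceeds $R$ in modulus, we replace $P_y$ by $0$. Define
\[
\phi(x)=\sum_{y\in R^{-1}\ZZ^2}\omega(R(x-y))\,P_y(x).
\]
This field is stationary, and its derivatives up to order two are bounded by $C_kR^3\le M$. This gives Proposition~\ref{prop:approx}(a).

On each square of the grid $R^{-1}\ZZ^2$, the function $\phi$ is a polynomial of degree at most $k+6$. The zero set of such a polynomial in a rectangle has at most $C_k$ components. If the polynomial is not identically zero, the length of this set is at most $C_k$ times the diameter of the rectangle (see \cite{YC}). A square of side $3R$ meets $O(R^4)$ grid squares, so Proposition~\ref{prop:approx}(b) follows.

Next, write $\psi-\phi=\sum_y\omega(R(\cdot-y))(\psi-P_y)$. On the support of each term the Taylor remainder is $O(R^{-k-1})$ and its gradient is $O(R^{-k})$, with random constants that have all moments by (H1). The omitted terms with $|z-y|>R$, and the replacement of $P_y$ by $0$, contribute less than any power of $1/R$ in mean square. Therefore
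\begin{equation}\label{eq:taylor}
\EE\|\psi-\phi\|_{C^1(Q)}^2\le C_kR^{-2k}.
\end{equation}
Chebyshev's inequality gives the first statement of Proposition~\ref{prop:approx}(c). The second is proved in Section~\ref{s:5.3}.

\subsection{Proof of Proposition \ref{prop:W}}

\begin{lemma}\label{lem:homeo}
Let $f$ solve \eqref{eq:cell} and let $g$ be its conjugate. Suppose that, for some $e\ne0$,
\[
\nabla f(s\,\cdot)\rightharpoonup e,\qquad\nabla g(s\,\cdot)\rightharpoonup(h-JD)e
\]
weakly in $L^2_{\rm loc}$ as $s\to\infty$. Then $(g,f)$ is a homeomorphism of $\RR^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:conj}, $\det(\nabla g,\nabla f)=\kappa|\nabla f|^2$ and $|\nabla g|\le2M|\nabla f|$. So $G=g+if$ is quasiregular. By the Stoilow factorization \cite{AIM}, $G=F\circ\Phi$, where $F$ is entire and $\Phi$ is a quasiconformal homeomorphism of the plane.

The maps $s^{-1}(G(s\,\cdot)-G(0))$ have the same distortion bound, and their gradients are bounded in $L^2_{\rm loc}$. By the H\"older estimate for quasiregular maps they are locally equicontinuous. They therefore converge locally uniformly to a linear map, whose Jacobian is $e\cdot De>0$. Hence $G$ is proper and has degree one, and $F$ is a polynomial of degree one.
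\end{proof}

We have $\av{\nabla g_e}=-J(D+hJ)e=(h-JD)e$. By the ergodic theorem and linearity in $e$, almost surely Lemma~\ref{lem:homeo} applies to all $f_e$ with $e\ne0$.

Suppose that $(f_1,f_2)$ takes the same value at two points $x\ne y$. Then $f_e(x)=f_e(y)$ for all $e$. The linear form $e\mapsto g_e(x)-g_e(y)$ vanishes at some $e\neq0$, which contradicts the lemma. So $(f_1,f_2)$ is injective, and its Jacobian $W$ does not change sign. By ergodicity this sign is deterministic.

For functions $u_1,u_2$ with stationary square integrable gradients, the orthogonality of potential and solenoidal fields \cite{JKO} gives
\[
\av{\det(\nabla u_1,\nabla u_2)}=\det(\av{\nabla u_1},\av{\nabla u_2}).
\]
Taking $u_j=f_j$ we get $\av W=1$, and hence $W\ge0$. Taking $u_j=g_j-tf_j$ and using \eqref{eq:conj}, we get
\[
\av{((\phi-t)^2+\kappa^2)W}=\det(h-t-JD)=(h-t)^2+\det D,
\]
because $\operatorname{tr}(JD)=0$. This proves (a) and (b).

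For (c) we show that the energy cannot concentrate on a very unlikely local event.

\begin{lemma}\label{lem:resample}
Let $r\ge R$, and let $X\ge0$ depend only on those $\psi_z$ with $|z|\le r$. Then for $|e|=1$
\[
\EE\Big[X\int_{|x|\le r}|\nabla f_e|^2dx\Big]\le Cr^2(M/\kappa)^4\,\EE X .
\]
\end{lemma}

\begin{proof}
Replace the $\psi_z$ with $|z|\le r$ by independent copies, and let $\phi'$ and $f_e'$ be the resulting field and solution. They are independent of $X$, and $\phi'=\phi$ outside the disc $\Omega=\{|x|\le3r\}$. By the Lax--Milgram lemma there is $w$ such that
\[
\dv\big((\kappa+\phi J)\nabla w\big)=\dv\big((\phi'-\phi)J\nabla f_e'\big),\qquad
\kappa\|\nabla w\|_{L^2(\RR^2)}\le2M\|\nabla f_e'\|_{L^2(\Omega)}.
\]
The function $u=f_e'+w-f_e$ solves \eqref{eq:cell}. Let $\tilde u$ be its conjugate. The fields $\phi$ and $\phi'$ have the same law, and $\nabla w\in L^2(\RR^2)$. By the ergodic theorem, both $\nabla u(s\,\cdot)$ and $\nabla\tilde u(s\,\cdot)$ therefore tend weakly to $0$.

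Fix $x\neq y$. The increment of $(g_{e'}+t\tilde u,\ f_{e'}+tu)$ between $x$ and $y$ is a linear function of $(e',t)\in\RR^3$ with values in $\RR^2$. It vanishes for some $(e',t)\ne0$. Lemma~\ref{lem:homeo} forces $e'=0$, so $u(x)=u(y)$. Thus $\nabla f_e=\nabla f_e'+\nabla w$, and
\[
\int_\Omega|\nabla f_e|^2dx\le C(M/\kappa)^2\int_\Omega|\nabla f_e'|^2dx .
\]
We multiply by $X$ and use independence. It remains to note that $\av{|\nabla f_e|^2}\le(2M/\kappa)^2$, since
\[
\kappa\av{|\nabla f_e|^2}=e\cdot\av{(\kappa+\phi J)\nabla f_e}\le2M\av{|\nabla f_e|^2}^{1/2}.\qedhere
\]
\end{proof}

The Jacobian $W$ is at most the sum of $|\nabla f_e|^2$ over the two standard basis vectors. Apply Lemma~\ref{lem:resample} with $X=\one_{\mathcal E}$ and $r=10\Lambda$. Since $M\le1/\kappa$, we obtain
\[
\EE\Big[\one_{\mathcal E}\int_\QQ W\,dx\Big]\le C\Lambda^2\kappa^{-8}\kappa^{20}\le\kappa^{10}|\QQ| .
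\]
This proves (c). \qed

\subsection{Comparison of the effective diffusivities}\label{s:5.3}
Let $|e|=1$ and $T\ge M$, and let $f_e^T$ solve the cell problem for $\psi^T$. Then $|\psi^T-\phi|\le|\psi-\phi|$. Subtracting the two cell problems and testing with $f^T_e-f_e$, we get
\[
\kappa\av{|\nabla f_e^T-\nabla f_e|^2}^{1/2}\le\av{|\psi-\phi|^2|\nabla f_e|^2}^{1/2}.
\]
Put $r_j=2^{j+2}R$ and
\[
X_0=\sup_Q\Big|\sum_{|z|\le r_0}\psi_z(\cdot-z)-\phi\Big|,\qquad
X_j=\sup_Q\Big|\sum_{r_{j-1}<|z|\le r_j}\psi_z(\cdot-z)\Big|,\quad j\ge1 .
\]
Then $|\psi-\phi|\le\sum_jX_j$ on $Q$, and $X_j$ depends only on those $\psi_z$ with $|z|\le r_j$. By (H1) and \eqref{eq:taylor}, $\EE X_j^2\le C_kr_j^{-2k}$. Minkowski's inequality and Lemma~\ref{lem:resample}, applied to each $X_j^2$, yield
\begin{equation}\label{eq:last}
\av{|\nabla f_e^T-\nabla f_e|^2}^{1/2}\le C_k\kappa^{-1}(M/\kappa)^2\sum_{j\ge0}r_j^{1-k}\le C_k\kappa^{-3}R^{9-k}.
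\end{equation}
The derivation of \eqref{eq:last} is valid for fixed $\kappa\le1$ and every large integer $R$. Letting $R\to\infty$ shows that $\nabla f_e^T$ converges in mean square as $T\to\infty$, so the limit defining $D(\psi)$ exists.

For $R=\lceil\kappa^{-\eta}\rceil$ and small $\kappa$, the right-hand side of \eqref{eq:last} is at most $1/4$, whereas $\av{|\nabla f_e|^2}\ge1$. By \eqref{eq:energy},
\[
\tfrac9{16}\,e\cdot D(\phi)e\le e\cdot D(\psi^T)e\le\tfrac{25}{16}\,e\cdot D(\phi)e .
\]
Letting $T\to\infty$ completes the proof of Proposition~\ref{prop:approx}. \qed

\end{document}
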